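# Distributed triangle detection needs Ω(log n / log log n) rounds, and a tight meta-theorem for sparse networks

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that randomized triangle detection in the CONGEST model requires $\Omega(\log n/\log\log n)$ rounds, even in networks with at most one cycle. The best previous lower bound, for unrestricted networks, was $\Omega(\log\log n)$.

We match this bound for all local first-order formulas: on every class of bounded expansion they can be evaluated deterministically in $O(\log n/\log\log n)$ rounds. The same algorithm takes $O(1)$ rounds on classes of bounded pathwidth and $n^{o(1)}$ rounds on nowhere dense classes. Among subgraph-closed classes, nowhere denseness is exactly the limit of subpolynomial round complexity.

## 1. Introduction

**Model.** The network is a connected $n$-node graph $G$ of diameter $D$. Nodes know $n$ and have distinct identifiers in $\{1,\dots,n^3\}$. In each round a node may send $B$ bits over each incident edge. Unless stated otherwise, $B=\Theta(\log n)$. Local computation is free.

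An algorithm *detects* a graph $H$ if, with probability at least $2/3$, some node rejects when $G$ contains $H$ as a subgraph, and all nodes accept otherwise.

First-order (FO) formulas use equality, adjacency and finitely many vertex colors. To *evaluate* $\varphi(x)$, every node $v$ must learn whether $G\models\varphi(v)$. The formula is *local* if, for some fixed $r$, its truth at $v$ is always the same in $G$ and in the subgraph induced by the ball $N_r(v)$.

### Previous results

Fomin, Fraigniaud, Montealegre, Rapaport and Todinca [12] showed that monadic second-order (MSO) sentences can be decided in $O(1)$ rounds on graphs of bounded treedepth. They asked where the boundary of tractability lies for FO. They also restated a question of Nešetřil and Ossona de Mendez [18]: can local formulas be evaluated in $O(\log n)$ rounds on classes of bounded expansion?

Blin et al. [4] answered the latter question positively, and obtained $O(D+\log n)$ rounds for arbitrary FO sentences. These results do not determine whether the logarithm is necessary. Nor do they reach nowhere dense classes, the limit of sequential tractability among subgraph-closed classes [13].

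Lower bounds have been hard to prove even for the formula "$x$ lies in a triangle". Triangles can be detected in $\tilde O(n^{1/3})$ rounds in general graphs [6]. Standard reductions from two-party communication give no lower bound, and a polynomial lower bound would imply new circuit lower bounds [8]. For years only one-round algorithms were ruled out [1, 11].

The best bound we know of is $\Omega(\log\log n)$, due to Assadi and Sundaresan [2]. They name $\Omega(\log n)$ as the realistic target and ask to close the gap.

### New results

**Theorem 1.** Let $H$ be a fixed connected graph containing a cycle, and let $B\ge\log n$. Detecting $H$ with bandwidth $B$ requires $\Omega(\log n/\log B)$ rounds. This holds even with shared randomness, with initial knowledge of the neighbors' identifiers, and under the promise that $G$ is either a tree or a copy of $H$ with trees attached.

In particular, triangle detection in CONGEST requires $\Omega(\log n/\log\log n)$ rounds.

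For a class $\mathcal C$, let $w_r(n)$ be the largest weak $r$-coloring number of a graph in $\mathcal C$ with at most $n$ vertices. Section 3 recalls the definitions.

**Theorem 2.** For every nowhere dense class $\mathcal C$ and FO formula $\varphi(x)$, there are a constant $c$ and a deterministic algorithm that evaluates $\varphi$ on $\mathcal C$. It takes
$$T(n)=O\!\left(\frac{\log n}{\log\log n}+w_c(n)^c\right)$$
rounds if $\varphi$ is local, and $O(D)+T(n)$ rounds in general. Thus:

1. $T(n)=n^{o(1)}$ for every nowhere dense class.
2. $T(n)=O(\log n/\log\log n)$ for every class of bounded expansion.

On classes of bounded pathwidth, one can take $T(n)=O(1)$.

**Theorem 3.** Let $\mathcal C$ be closed under subgraphs. If $\mathcal C$ is nowhere dense, every local formula can be evaluated on colored graphs from $\mathcal C$ in $n^{o(1)}$ rounds. Otherwise, some local formula requires $\Omega(\sqrt n/\log n)$ rounds.

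By Theorems 1 and 2, the worst-case complexity of local formulas is $\Theta(\log n/\log\log n)$ on planar graphs, with or without randomness. The same holds on every class of bounded expansion that contains all graphs with at most one cycle.

The pathwidth case recovers the constant-round bound for MSO sentences in [12]. Indeed, connected graphs of bounded treedepth have bounded pathwidth and diameter, and MSO collapses to FO on them [9].

Theorem 1 is a factor $\log\log n$ short of the target in [2], which remains open for general graphs. By Theorem 2, that target cannot be reached on any class of bounded expansion.

### Methods

The lower bound rests on a de Finetti-type theorem for interactive protocols. A node of large degree in a tree behaves, on any few of its edges, almost as if it had drawn a hidden state in advance and then held independent conversations. Nodes that behave exactly in this way cannot notice a cycle. We show that the approximation survives when such nodes are wired into an arbitrary fixed graph. All rounds are handled at once, so polylogarithmic degree suffices. The conditioning step comes from correlation rounding [19] and information-theoretic de Finetti theorems [5].

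The upper bound combines the peeling of Barenboim and Elkin [3] with the covers and splitter strategy of Grohe, Kreutzer and Siebertz [13]. It also uses a version of the rank-preserving locality theorems of Grohe and Schweikardt [14] and Dreier and Toruńczyk [7], which we prove in the form we need.

Section 2 is independent of the later sections and has its own notation.

## 2. The lower bound

We write $\mathbb H$, $\mathbb I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy, all in nats. Total variation distance is denoted by $\mathrm{TV}$.

### 2.1 Protocols and boxes

Fix a number of rounds $r\ge1$, a finite message alphabet $\mathcal M$, and integers $m_0>h\ge1$. Put $\Delta=m_0^2$.

In a *protocol*, each node independently draws a *seed*. The seed consists of an identifier from a fixed finite distribution and a uniformly random numbering of the node's edges. Identifiers may coincide. All nodes then follow the same deterministic rule: their messages and final verdict depend on their identifier, their degree, and the messages received so far on each numbered edge.

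The *transcript* of an edge, seen from one endpoint, is
$$\tau=(y_1,z_1,\dots,y_r,z_r)\in\mathcal M^{2r},$$
where $y_t$ is sent and $z_t$ is received in round $t$. Let $\bar\tau$ be the same transcript seen from the other endpoint. Let $\tau^{<t}$ denote its first $t-1$ rounds. A random transcript has entropy at most
$$L=2r\ln|\mathcal M|.$$

A *$k$-box* is a finite rooted tree with $k$ additional dangling edges at the root, in which every node of depth at most $r$ has degree $\Delta$. Dangling edges count towards the degree.

Let $f_k(\tau_1,\dots,\tau_k)$ be the probability that a $k$-box, when fed the incoming messages of $\tau_1,\dots,\tau_k$ on its dangling edges, emits their outgoing messages. Nodes of depth greater than $r$ cannot affect this event. So $f_k$ is the same for all $k$-boxes. It is symmetric in its arguments, because edges are numbered randomly.

Let $F$ be a simple graph without isolated vertices. A *network over $F$* is obtained by placing a $\deg_F(u)$-box at each $u\in V(F)$ and joining the dangling edges according to $F$.

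For an assignment $\boldsymbol\tau$ of transcripts to $E(F)$, let $\boldsymbol\tau_u$ list the transcripts at $u$, as seen from $u$. By induction on the rounds, the execution produces $\boldsymbol\tau$ exactly when every box, fed its prescribed incoming messages, emits its prescribed outgoing messages. These events concern disjoint sets of seeds. Hence the transcripts have law
$$P_F(\boldsymbol\tau)=\prod_{u\in V(F)}f_{\deg u}(\boldsymbol\tau_u).\tag{1}$$

A *strategy* is a function
$$s(\tau)=\prod_{t=1}^r s_t(y_t\mid\tau^{<t}),$$
where each $s_t(\cdot\mid\tau^{<t})$ is a probability distribution on $\mathcal M$. For two strategies $s,s'$, the product $s(\tau)s'(\bar\tau)$ is a probability distribution: it is the law of their conversation.

The function $g=f_1$ is a strategy. Its factor $g_t$ is the conditional law of the next message of a 1-box, given the transcript so far.

### 2.2 Decoupling at one node

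Join a single node to $\Delta$ identical 1-boxes. Let $X_1,\dots,X_\Delta$ be the transcripts seen from this center. They are exchangeable. The center together with the last $\Delta-k$ boxes is a $k$-box. By (1), $(X_1,\dots,X_k)$ therefore has law
$$P_k(\tau_1,\dots,\tau_k)=f_k(\tau_1,\dots,\tau_k)\prod_{j=1}^k g(\bar\tau_j).$$

**Lemma 4.** There are a finite distribution $\pi$ and strategies $g^\sigma$, indexed by its outcomes $\sigma$, with the following property. Define
$$f'_k(\tau_1,\dots,\tau_k)=\sum_\sigma\pi(\sigma)\prod_{j=1}^k g^\sigma(\tau_j),\qquad P'_k=f'_k\cdot\prod_{j=1}^k g(\bar\tau_j).$$
Then, for all $1\le k\le h$,
$$\mathrm{TV}(P_k,P'_k)\le\delta:=h\sqrt{L/m_0}.$$

*Proof.* **Choosing the hidden state.** Let $a_i=\mathbb H(X_1\mid X_2,\dots,X_{i+1})$. This sequence is nonincreasing and lies in $[0,L]$, so
$$\sum_{m=0}^{m_0-1}(a_m-a_{m+h})\le hL.$$
Fix $m<m_0$ with $a_m-a_{m+h}\le hL/m_0$. Let $\sigma=(X_{\Delta-m+1},\dots,X_\Delta)$, and let $\pi$ be its law. By exchangeability, for $k\le h$,
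$$\sum_{j=1}^k\mathbb H(X_j\mid\sigma)-\mathbb H(X_1,\dots,X_k\mid\sigma)=\sum_{j=0}^{k-1}(a_m-a_{m+j})\le\frac{h^2L}{m_0}.\tag{2}$$

Write $X_j=(Y_{j,1},Z_{j,1},\dots,Y_{j,r},Z_{j,r})$. Define the strategy $g^\sigma$ by
$$g^\sigma_t(y\mid\tau^{<t})=\Pr[Y_{1,t}=y\mid X_1^{<t}=\tau^{<t},\ \sigma],$$
choosing an arbitrary distribution when the condition has probability zero.

**Incoming messages are almost unbiased by $\sigma$.** Since $\sigma$ contains messages from all rounds, conditioning on it can change the law of what the center receives. This effect is measured by
$$\eta=\mathbb E\ln\frac{\Pr[X_1\mid\sigma]}{g^\sigma(X_1)\,g(\bar X_1)}
=\sum_{t=1}^r\mathbb E\ln\frac{\Pr[Z_{1,t}\mid X_1^{<t},Y_{1,t},\sigma]}{g_t(Z_{1,t}\mid\bar X_1^{<t})}.\tag{3}$$
The second equality is the chain rule; the factors for outgoing messages cancel.

Let $V_t=(X_j^{<t},Y_{j,t})_{j\le\Delta}$ for $t\le r$, and let $V_{r+1}=(X_j)_{j\le\Delta}$. Fixing a value of $V_t$ imposes one condition on the center's seed and a separate condition on each box, namely that it emit its first $t-1$ prescribed messages. Consequently, given $V_t$, the messages $Z_{1,t},\dots,Z_{\Delta,t}$ are independent, and $Z_{j,t}$ has law $g_t(\cdot\mid\bar X_j^{<t})$.

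Since conditioning reduces entropy, the $t$-th term of (3) is
$$\mathbb H(Z_{1,t}\mid V_t)-\mathbb H(Z_{1,t}\mid X_1^{<t},Y_{1,t},\sigma)\le\mathbb I(Z_{1,t};\sigma\mid V_t).$$
The first $\Delta-m$ indices are symmetric, and their incoming messages are conditionally independent. Hence
$$\begin{aligned}
(\Delta-m)\,\mathbb I(Z_{1,t};\sigma\mid V_t)
&\le\mathbb I(Z_{1,t},\dots,Z_{\Delta-m,t};\sigma\mid V_t)\\
&\le\mathbb H(\sigma\mid V_t)-\mathbb H(\sigma\mid V_{t+1}).
\end{aligned}$$
The right side telescopes over $t$, which gives
$$\eta\le\frac{\mathbb H(\sigma)}{\Delta-m}\le\frac{mL}{\Delta-m}\le\frac L{m_0}.\tag{4}$$

**Combining the estimates.** Consider the relative entropy of the law of $(\sigma,X_1,\dots,X_k)$ with respect to the distribution
$$\pi(\sigma)\prod_{j=1}^k g^\sigma(\tau_j)g(\bar\tau_j).$$
It equals the left side of (2) plus $k\eta$, so it is at most $2h^2L/m_0$. Discarding $\sigma$ gives $\mathrm{KL}(P_k\Vert P'_k)\le2h^2L/m_0$. Pinsker's inequality, $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$, finishes the proof. ∎

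### 2.3 Decoupling in the presence of cycles

Define the *ideal law* $Q_F$ as follows. Each $u\in V(F)$ independently draws $\sigma_u\sim\pi$. Then, independently on each edge $uv$, the strategies $g^{\sigma_u}$ and $g^{\sigma_v}$ converse. Thus
$$Q_F(\boldsymbol\tau)=\prod_{u\in V(F)}f'_{\deg u}(\boldsymbol\tau_u).\tag{5}$$

Lemma 4 only concerns a box whose neighbors are independent. To handle cycles, we measure all errors under $Q_F$, where the neighbors' hidden states are independent by construction.

**Proposition 5 (decoupling).** If $F$ has maximum degree at most $h$, then
$$\mathrm{TV}(P_F,Q_F)\le3h\,|V(F)|\,\delta=\frac{3h^2|V(F)|\sqrt L}{\Delta^{1/4}}.$$

*Proof.* We use two elementary facts, the second for $x_i\ge0$:
$$\mathrm{TV}(P,Q)=\mathbb E_Q(1-P/Q)_+,\qquad\Big(1-\prod_i x_i\Big)_+\le\sum_i(1-x_i)_+.\tag{6}$$
We set $(1-a/b)_+=0$ when $b=0$, so all such expressions lie in $[0,1]$.

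Put $g'=f'_1$. A vertex $u$ of degree $k$ has $k$ distinct neighbors. So under $Q_F$ the tuple $\boldsymbol\tau_u$ has law
$$Q_k(\tau_1,\dots,\tau_k)=f'_k(\tau_1,\dots,\tau_k)\prod_{j=1}^k g'(\bar\tau_j).$$

We first compare $Q_k$ with $P'_k$. Let $\psi(\tau)=(1-g'(\bar\tau)/g(\bar\tau))_+$. Substituting $\bar\tau$ for $\tau$ in the sum gives
$$\mathbb E_{P_1}\psi=\sum_\tau g(\bar\tau)\,(g(\tau)-g'(\tau))_+=\mathrm{TV}(P_1,P'_1)\le\delta.$$
Hence $\mathbb E_{P'_1}\psi\le2\delta$. Each coordinate of $P'_k$ has law $P'_1$, and $Q_k/P'_k=\prod_j g'(\bar\tau_j)/g(\bar\tau_j)$. By (6),
$$\mathrm{TV}(Q_k,P'_k)\le2k\delta.$$

Next, $P_k/P'_k=f_k/f'_k$ on the support of $P'_k$. Therefore
$$\mathbb E_{Q_k}(1-f_k/f'_k)_+\le2k\delta+\mathbb E_{P'_k}(1-f_k/f'_k)_+=2k\delta+\mathrm{TV}(P_k,P'_k)\le3h\delta.$$
Finally, (1), (5) and (6) give
$$\mathrm{TV}(P_F,Q_F)\le\sum_{u\in V(F)}\mathbb E_{Q_{\deg u}}\big(1-f_{\deg u}/f'_{\deg u}\big)_+\le3h\,|V(F)|\,\delta.\qquad∎$$

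### 2.4 Proof of Theorem 1

Suppose an algorithm detects $H$ in $r\ge1$ rounds, and let $n$ be large. At the cost of one round and a constant factor in bandwidth, we may assume that nodes do not initially know their neighbors' identifiers. Thus $L=O(rB)$.

**The two networks.** Let $h=|V(H)|\ge3$. Fix a tree $C$ of maximum degree $h$ with a distinguished leaf $c_0$. Choose it so that, for each $k\in\{1,\dots,h\}$, it has $30h$ vertices of degree $k$, different from $c_0$ and pairwise at distance at least 3. A long enough caterpillar will do.

Let $F_0$ be $C$ with a new leaf attached to $c_0$. Let $F_1$ be the disjoint union of $C$ and $H$, plus one edge from $c_0$ to $H$. Both graphs depend only on $H$ and have maximum degree $h$.

Choose $m_0=O(rB)$, with $m_0>h$, so that the bound in Proposition 5 is at most $0.05$ for both graphs. The smallest $k$-box has at most $2\Delta^{r+1}$ nodes. Assume for contradiction that
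$$n\ge2|V(F_1)|\Delta^{r+1}.\tag{7}$$

Build $G_1$ over $F_1$ from smallest boxes. Then extend one leaf of the box at $c_0$ into a path, so that $G_1$ has exactly $n$ nodes. That leaf has depth $r+1$, so the result is still a box.

Build $G_0$ over $F_0$ using the same boxes on $C$. At the new leaf put a 1-box, padded in the same way to bring the total to $n$. This is possible because $\Delta\ge2h$, so the boxes on $H$ together are at least as large as the smallest 1-box.

Now $G_0$ is a tree, and $G_1$ is $H$ with trees attached.

**Reduction to a protocol.** Give the nodes independent uniform identifiers and random edge numberings. Two identifiers coincide with probability at most $1/(2n)$; extend the algorithm arbitrarily to such executions. Then
$$\Pr[\text{all accept in }G_0]-\Pr[\text{all accept in }G_1]\ge\frac13-\frac1n.\tag{8}$$
View the algorithm's coins as one shared string and one private string for each possible identifier. By averaging, we can fix all these strings so that (8) still holds. We now have a protocol in the sense of Section 2.1.

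**Comparing acceptance probabilities.** Feed the box at $u$ the incoming messages of $\boldsymbol\tau_u$. Let $\alpha_u(\boldsymbol\tau_u)$ be the probability that all its nodes accept, given that it emits the outgoing messages of $\boldsymbol\tau_u$. Set $\alpha_u=0$ if this condition has probability zero. The argument for (1) gives
$$\Pr[\text{all accept in }G_i]=\mathbb E_{P_{F_i}}\prod_{u\in V(F_i)}\alpha_u.$$
Replacing $P_{F_i}$ by $Q_{F_i}$ changes this by at most $0.05$.

The joint law of $(\boldsymbol\tau_u)_{u\in C}$ is the same under $Q_{F_0}$ and $Q_{F_1}$, because it involves only $C$ and one outside neighbor. Let $A$ be the common expectation of $\prod_{u\in C}\alpha_u$.

Under $Q_{F_1}$, the value $\mathbb E(1-\alpha_u)$ for $u\ne c_0$ depends only on the degree of $u$. Let $p$ be the largest such value. Vertices at pairwise distance at least 3 have disjoint closed neighborhoods, so their transcript tuples are independent under $Q_{F_1}$. By the choice of $C$,
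$$A\le(1-p)^{30h}.$$

Under the ideal laws, the acceptance probability is at most $A$ for $G_0$, and at least $\max(0,A-hp)$ for $G_1$. The difference is at most
$$\min\{e^{-30hp},\,hp\}\le0.1.$$
The left side of (8) is therefore at most $0.2$, a contradiction.

So (7) fails, which means $\log n=O(r\log(rB))$. If $r\ge\log n$ we are done. Otherwise $r\le B$, and $r=\Omega(\log n/\log B)$. ∎

## 3. Computing weak coloring orders

We turn to Theorem 2. From now on, hidden constants may depend on the class, the formula and any fixed radii. The algorithm may have finite lookup tables and the bound $w_c(n)$ built in.

Given a linear order on $V(G)$, a vertex $z$ is *weakly $r$-reachable* from $v$ if $z$ is the minimum of some $v$–$z$ path of length at most $r$. The *$r$-width* of the order is the largest number of vertices weakly $r$-reachable from one vertex. The *weak $r$-coloring number* $\mathrm{wcol}_r(G)$ is the least $r$-width of an order.

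The *$p$-subdivision* of a graph replaces each edge by a path with $p$ inner vertices. A class is *nowhere dense* if, for every $p$, the $p$-subdivision of some clique is not a subgraph of any member. We use three standard facts.

- **(S1)** A class has bounded expansion if and only if $w_r(n)=O(1)$ for every fixed $r$ [20].
- **(S2)** For a nowhere dense class, $w_r(n)=n^{o(1)}$ for every fixed $r$ [17].
- **(S3)** A nowhere dense class is *uniformly quasi-wide* [17]. That is, for every $r$ there is $s$ such that, for every $m$, there is $\ell$ with the following property. If $G$ is in the class and $Z\subseteq V(G)$ has at least $\ell$ elements, then there is a set $S$ of at most $s$ vertices such that some $m$ vertices of $Z\setminus S$ are pairwise at distance greater than $r$ in $G-S$.

We represent an order by giving each node an $O(\log n)$-bit key that includes its identifier.

**Clusters.** Suppose we have an order of $r$-width at most $K$, and let $U\subseteq V(G)$. The *$r$-cluster* $X_z$ of $z\in U$ is the ball of radius $r$ around $z$ in $G[\{u\in U:u\ge z\}]$. If $v\in X_z$, then $z$ is weakly $r$-reachable from $v$. So every vertex lies in at most $K$ clusters.

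All clusters can be built in $O(K)$ rounds by simultaneous breadth-first searches. On joining a cluster, a vertex announces the root's key and its own path to the root. It makes at most $K$ such announcements. Each cluster thus gets a spanning tree of depth at most $r$. Each vertex learns its paths to the roots and the cluster memberships of its neighbors.

**Lemma 6.** Fix $\rho$. Given integers $\lambda\ge2$ and $w\ge\mathrm{wcol}_{3\rho}(G)$, an order of $\rho$-width $(\lambda w)^{O(1)}$ can be computed deterministically in
$$O(\log n/\log\lambda)+(\lambda w)^{O(1)}$$
rounds. On graphs of bounded pathwidth, an order of $\rho$-width $O(1)$ can be computed in $O(1)$ rounds.

*Proof.* The order of the identifiers has $0$-width 1. For $r<\rho$, we show how to turn an order of $r$-width at most $K$ into an order of $(r+1)$-width at most $1+Kd$, where $d=4\lambda Kw$. Doing this $\rho$ times gives the required width.

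Build the $r$-clusters of $G$. Define a digraph $\Gamma$ on $V(G)$, with an arc $z\to u$ whenever $u\ne z$ and $u$ lies in $X_z$ or has a neighbor in $X_z$.

**$\Gamma$ is sparse.** For the analysis only, fix an order $\prec$ of $(3r+1)$-width at most $w$. Let $\mu(z)$ be the $\prec$-minimum of $X_z$.

Suppose $u$ and $z$ are joined by an arc in either direction, and $\mu(z)\preceq\mu(u)$. The clusters $X_u$ and $X_z$ intersect or are joined by an edge. So their union contains a path of length at most $3r+1$ from $u$ to $\mu(z)$. Hence $\mu(z)$ is weakly $(3r+1)$-reachable from $u$ under $\prec$.

For a given $u$, this leaves at most $w$ choices of $\mu(z)$, and then at most $K$ choices of $z$. Every vertex set $Y$ therefore spans at most $2Kw|Y|$ arcs.

**Peeling.** In each step, remove all vertices whose in-degree plus out-degree in the remaining digraph is at most $d$. Less than a $1/\lambda$ fraction survives, so $\lceil\log n/\log\lambda\rceil$ steps remove everything.

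In the new order, vertices removed later are smaller, and ties are broken by identifier. Every vertex then has at most $d$ smaller out-neighbors.

**Width.** Let $u\ne v$ be weakly $(r+1)$-reachable from $v$ in the new order, along a path $P$. Let $z$ be the minimum of $P-u$ in the old order. Then $P-u\subseteq X_z$. Thus $v\in X_z$, the arc $z\to u$ exists, and $u$ is smaller than $z$ in the new order. Given $v$, there are at most $K$ choices of $z$ and then at most $d$ choices of $u$.

**Rounds.** Extend the tree of $X_z$ by attaching each out-neighbor of $z$ outside $X_z$ as a leaf. An edge belongs to this tree only if one of its ends is in $X_z$. So each edge belongs to at most $2K$ extended trees, and both ends can learn their list in $O(K)$ rounds.

In a peeling step, every root broadcasts whether it remains. It also collects the number of its remaining out-neighbors, with all partial sums capped at $d+1$. This tells every vertex whether to leave.

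Messages that share an edge are concatenated in the order of their roots, so no identifiers need to be sent. A step thus consists of $O(1)$ exchanges of $O(K\log d)$ bits per edge, and takes $O(1+K\log d/\log n)$ rounds. All steps together take $O(\log n/\log\lambda+K\log d)$ rounds.

**Bounded pathwidth.** Suppose $G$ has a path decomposition with bags of size at most $b$. Replace each bag by the set of those $z$ for which $X_z$ meets it. This is a path decomposition of the graph underlying $\Gamma$, with bags of size at most $Kb$. That graph therefore does not contain the complete ternary tree $T$ of height $Kb$, whose pathwidth is $Kb$.

Now use the threshold $d=2|V(T)|$. A vertex that survives $t$ steps has more than $|V(T)|$ distinct neighbors that survive $t-1$ steps. From a vertex surviving $Kb$ steps we could thus embed $T$ greedily. So $Kb$ steps suffice, and all parameters remain constant. ∎

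## 4. Types and locality

Fix $q\ge1$ and a finite set of colors. Put
$$d_0=1,\qquad e_j=8^{q^2+1}d_{j-1},\qquad d_j=2e_j\quad(1\le j\le q).$$

Let $A$ be a colored graph, and let $\bar a=(a_1,\dots,a_k)$ be a tuple of vertices with $k\ge1$ and $k+j\le q+1$. Its *atomic type* $\mathrm{at}_j(A,\bar a)$ records the colors of the $a_i$ and their pairwise distances, capped at $d_j+1$.

Set $\mathrm{tp}_0=\mathrm{ltp}_0=\mathrm{at}_0$. For $j\ge1$, the *type* $\mathrm{tp}_j(A,\bar a)$ consists of $\mathrm{at}_j(A,\bar a)$ and the sets
$$S=\{\mathrm{tp}_{j-1}(A,\bar ac):c\in V(A)\},\qquad S_i=\{\mathrm{tp}_{j-1}(A,\bar ac):\mathrm{dist}(a_i,c)\le e_j\}\quad(i\le k).$$
The *local type* $\mathrm{ltp}_j(A,\bar a)$ consists of $\mathrm{at}_j(A,\bar a)$ and the sets
$$L_i=\{\mathrm{ltp}_{j-1}(A,\bar ac):\mathrm{dist}(a_i,c)\le e_j\}\quad(i\le k).$$

There are finitely many types. Below, "determines" always means by a function that does not depend on the graph.

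**Lemma 7.**

1. $\mathrm{tp}_j$ determines $\mathrm{ltp}_j$ and the truth of all formulas of quantifier rank at most $j$.
2. $\mathrm{ltp}_j(A,\bar a)$ determines $\mathrm{ltp}_{j'}$ of every nonempty subtuple, in any order, for all $j'\le j$.
3. If $\mathrm{dist}(\bar a,\bar b)>d_j$, then $\mathrm{ltp}_j(A,\bar a)$ and $\mathrm{ltp}_j(A,\bar b)$ determine $\mathrm{ltp}_j(A,\bar a\bar b)$.
4. If $X\supseteq N_{2d_q}(v)$, then $\mathrm{ltp}_q(A,v)=\mathrm{ltp}_q(A[X],v)$.

*Proof.* Item 1, and item 2 for $j'=j$, follow directly by induction on $j$. To lower the level in item 2, take any member of the nonempty set $L_1$ and drop the last vertex of the tuple.

For item 3, the atomic type is clearly determined. If $c$ is within distance $e_j$ of $a_i$, then $\mathrm{dist}(\bar ac,\bar b)>d_j-e_j\ge d_{j-1}$. By induction and item 2, $\mathrm{ltp}_{j-1}(A,\bar a\bar bc)$ is determined by $\mathrm{ltp}_{j-1}(A,\bar ac)$ and $\mathrm{ltp}_j(A,\bar b)$. The case of $c$ near $\bar b$ is symmetric.

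For item 4, every vertex reached by unfolding the definition lies within distance $e_q+\dots+e_1\le d_q$ of $v$. Every distance test from such a vertex has threshold at most $d_q$. ∎

A vertex set is *$s$-scattered* if its members are pairwise at distance greater than $s$. Call $v$ a *$\theta$-vertex* if its local type, at the level of $\theta$, is $\theta$.

A *table* of $A$ has one entry for each single-vertex local type $\theta$ of level below $q$ and each $s\le d_q$. The entry is $\min(q+1,|Y|)$, where $Y$ is some inclusion-maximal $s$-scattered set of $\theta$-vertices. A graph may have several tables.

**Lemma 8** (after [7, 14]). Any table of $A$, together with $\mathrm{ltp}_j(A,\bar a)$, determines $\mathrm{tp}_j(A,\bar a)$.

*Proof.* Suppose that $A$ and $A^*$ share a table and that $\mathrm{ltp}_j(A,\bar a)=\mathrm{ltp}_j(A^*,\bar b)$. We show by induction on $j$ that the types are equal. The case $j=0$ is trivial, so let $j\ge1$. Then $k\le q$.

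By induction, equality of the sets $L_i$ gives equality of the sets $S_i$. By symmetry, it remains to find a match in $A^*$ for a vertex $c\in V(A)$ with $\mathrm{dist}(c,\bar a)>e_j$.

Put $\theta=\mathrm{ltp}_{j-1}(A,c)$ and $\rho=d_{j-1}$. Suppose $A^*$ has a $\theta$-vertex $c^*$ at distance greater than $\rho$ from $\bar b$. Then Lemma 7(3) and induction give $\mathrm{tp}_{j-1}(A,\bar ac)=\mathrm{tp}_{j-1}(A^*,\bar bc^*)$, as required. So assume that no such vertex exists.

There are fewer than $q^2+1$ pairs in $\bar a$. Hence, for some $s=8^t\rho$ with $0\le t\le q^2$, no pair has distance in $(s,8s]$. Since $8s\le e_j$, distances up to $8s$ agree in $\bar a$ and $\bar b$.

Let $I$ be the set of indices $i$ for which some $\theta$-vertex is within distance $\rho$ of $a_i$. This can be read from the sets $L_i$, so $\bar b$ gives the same $I$. By the choice of $s$, being at distance at most $s$ is an equivalence relation on $I$, and it is the same for both tuples. Let $N\le q$ be its number of classes.

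In $A^*$, every $\theta$-vertex is within distance $\rho$ of one of these classes. So the $\theta$-vertices form $N$ nonempty groups. Distances inside a group are at most $s+2\rho\le3s$. Distances between groups exceed $8s-2\rho\ge6s$. Every maximal $3s$-scattered set of $\theta$-vertices in $A^*$ thus has exactly $N$ elements.

In $A$, choose one $\theta$-vertex within distance $\rho$ of each class, and add $c$. These $N+1$ vertices are $6s$-scattered. A maximal $3s$-scattered set of $\theta$-vertices has a member within distance $3s$ of each of them, and these members are distinct. So it has at least $N+1$ elements. This contradicts the shared table. ∎

For a list $W$ of boundedly many vertices, let $A_W$ be the following colored graph. First add to the color of every vertex its distances in $A$ to the members of $W$, capped at $d_q+1$. Then delete all edges incident with $W$.

**Lemma 9.** $\mathrm{tp}_j(A_W,\bar a)$ determines $\mathrm{tp}_j(A,\bar a)$.

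*Proof.* For $s\le d_q$, we have $\mathrm{dist}_A(x,y)\le s$ if and only if
$$\mathrm{dist}_{A_W}(x,y)\le s\quad\text{or}\quad\mathrm{dist}_A(x,w)+\mathrm{dist}_A(w,y)\le s\ \text{ for some }w\in W.$$
The second alternative can be read from the new colors of $x$ and $y$. This handles atomic types.

By induction, there is a map from level-$(j-1)$ types in $A_W$ to those in $A$. The set $S$ of $A$ is the image of the set $S$ of $A_W$. The set $S_i$ of $A$ is the image of the union of two sets from $A_W$: the set $S_i$, and the members of $S$ whose colors satisfy the second alternative for $a_i$, $c$ and $s=e_j$. ∎

**Computing a table.** Suppose the vertices of a subgraph $A$ know their local types, and the network has a rooted tree of depth $t$ spanning $V(A)$. This tree may use edges outside $A$. Then all vertices can learn a table of $A$ in $O(t+1)$ rounds.

For each of the constantly many entries $(\theta,s)$, repeat the following at most $q+1$ times. Use the tree to select the $\theta$-vertex of least identifier that is not yet excluded. Then exclude its radius-$s$ ball in $A$ by flooding. The entry is the number of vertices selected.

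## 5. Proof of Theorem 2

**Lemma 10.** Let $\mathcal C$ be nowhere dense, and fix $R\ge2d_q$. Suppose a colored graph $G\in\mathcal C$ is given with an order of $2R$-width at most $K$. In $O(K^{\ell})$ rounds, for a constant $\ell$, every node $v$ can compute $\mathrm{tp}_q(G[X],v)$ for some set $X\supseteq N_R(v)$.

*Proof.* We give a recursive procedure for this task on an induced subgraph $A=G[U]$ with additional colors. By Lemma 7(1) and 7(4), its output also determines $\mathrm{ltp}_q(A,v)$. The first call has $U=V(G)$, and a call with $U=\varnothing$ does nothing.

Build the $2R$-clusters of $A$. By flooding, each $v$ finds the minimum vertex $z(v)$ of its radius-$R$ ball in $A$. Every vertex of this ball is reachable from $z(v)$ in at most $2R$ steps inside the ball. So the ball is contained in $X_{z(v)}$.

Process all clusters $X=X_z$ in parallel, as follows.

1. The root $z$ broadcasts its tree paths to the roots of this cluster and of all enclosing clusters in the recursion. Let $W$ list the vertices of these paths that lie in $X$. In particular, $z\in W$.
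2. Compute the colors of $A'=(A[X])_W$ by flooding from the members of $W$.
3. Call the procedure on $X\setminus W$ with these colors. The vertices of $W$ are isolated in $A'$, so every $v\in X$ now knows $\mathrm{ltp}_q(A',v)$.
4. Compute a table of $A'$ using the tree of $X$.
5. By Lemmas 8 and 9, every $v\in X$ obtains $\mathrm{tp}_q(A',v)$, and then $\mathrm{tp}_q(A[X],v)$.

Each node $v$ returns the value for $X_{z(v)}$.

**The recursion has bounded depth.** This is the splitter argument of [13]. Take $s$ from (S3) for radius $2R$, and take $\ell$ for $m=2s+2$.

Suppose some branch of the recursion has $\ell$ nested clusters $X_1,\dots,X_\ell$, with roots $z_i$ and lists $W_i$. Then $X_{i+1}\subseteq X_i\setminus W_i$, so the roots are distinct. By (S3), there are a set $S$ with $|S|\le s$ and indices
$$i_1<j_1<i_2<j_2<\dots<i_{s+1}<j_{s+1}$$
whose roots lie outside $S$ and are pairwise at distance greater than $2R$ in $G-S$.

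Let $P_t$ be the path from $z_{j_t}$ to $z_{i_t}$ in the tree of $X_{i_t}$. It has length at most $2R$. By the definition of $W_{j_t}$, it is disjoint from $X_{j_t}\setminus W_{j_t}$, and this set contains all the later paths. So $P_1,\dots,P_{s+1}$ are pairwise disjoint. One of them avoids $S$, which is a contradiction.

**Rounds.** The depth is less than $\ell$, so all lists and color sets have bounded size. At depth $i$, every vertex belongs to at most $K^i$ clusters. Apart from its recursive call, each cluster needs $O(1)$ rounds of messages from its members.

Tag each message with its sequence of roots, which takes $O(\log n)$ bits. Run all calls of the same depth in lockstep. The total is $O(K^\ell)$ rounds. ∎

We now prove Theorem 2. Let $q\ge1$ bound the quantifier rank of $\varphi$. Take $R\ge2d_q$; if $\varphi$ is local, also take $R$ at least its locality radius. Apply Lemma 6 with $\rho=2R$ and $w=w_{6R}(n)$, and then apply Lemma 10. For some constant $a\ge1$, this takes
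$$O\big(\log n/\log\lambda+(\lambda w)^a\big)$$
rounds.

Choose $\lambda=\max\{2,\lfloor(\log n)^{1/(4a)}\rfloor\}$. Since $(\lambda w)^a\le\lambda^{2a}+w^{2a}$, the number of rounds is
$$O\big(\log n/\log\log n+w^{2a}\big).$$
This is the claimed $T(n)$, with $c=\max(6R,2a)$. Items 1 and 2 of the theorem follow from (S2) and (S1). Classes of bounded pathwidth are nowhere dense, and for them both lemmas take $O(1)$ rounds.

If $\varphi$ is local, its truth at $v$ is the same in $G$ and in $G[X]$, because the relevant ball is the same. So $v$ reads the answer from $\mathrm{tp}_q(G[X],v)$.

For general $\varphi$, each node knows $\mathrm{ltp}_q(G,v)$. In $O(D)$ more rounds, elect a leader, build a breadth-first search tree, and compute a table of $G$. By Lemma 8, each node obtains $\mathrm{tp}_q(G,v)$, and hence the answer. ∎

**Corollary 11.** Let $H$ be a fixed connected planar graph. Detecting $H$ in planar networks takes $O(1)$ rounds if $H$ is a tree, and $\Theta(\log n/\log\log n)$ rounds otherwise.

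*Proof.* Fixed trees can be detected in $O(1)$ rounds in every network [10, 16]. For other $H$, the networks in Theorem 1 are planar, which gives the lower bound. The formula "$x$ lies in a copy of $H$" is local, so Theorem 2 gives the upper bound. ∎

## 6. Proof of Theorem 3

The nowhere dense case is Theorem 2. Otherwise, since $\mathcal C$ is closed under subgraphs, it contains the $p$-subdivision of every graph for some $p\ge1$. We use a standard reduction from set disjointness.

Take two complete bipartite graphs, one with sides $\{a_i\}_{i\le N}$ and $\{a'_j\}_{j\le N}$, the other with sides $\{b_i\}_{i\le N}$ and $\{b'_j\}_{j\le N}$. Add the edges $a_ib_i$ and $a'_jb'_j$. The $p$-subdivision of this graph is connected, belongs to $\mathcal C$, and has $n=\Theta(N^2)$ vertices.

Alice and Bob hold sets $U,U'\subseteq[N]^2$. Alice colors red the inner vertices of the path for $a_ia'_j$ whenever $(i,j)\in U$. Bob colors blue the inner vertices of the path for $b_ib'_j$ whenever $(i,j)\in U'$.

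Consider the local formula "$x$ lies on a cycle of length $4(p+1)$ that contains a red and a blue vertex". Such a cycle must be the subdivision of a 4-cycle $a_i,a'_j,b'_j,b_i$. So the formula holds at some vertex if and only if $U\cap U'\ne\varnothing$.

The two players' sides are separated by $2N$ edges. They can therefore simulate $T$ rounds with $O(TN\log n)$ bits of communication. Randomized set disjointness on $N^2$ elements requires $\Omega(N^2)$ bits [15]. Hence $T=\Omega(\sqrt n/\log n)$. ∎

## References

1. A. Abboud, K. Censor-Hillel, S. Khoury, C. Lenzen. Fooling views: a new lower bound technique for distributed computations under congestion. *Distributed Computing*, 2020.
2. S. Assadi, J. Sundaresan. Distributed triangle detection is hard in few rounds. arXiv:2504.01802, 2025.
3. L. Barenboim, M. Elkin. Sublogarithmic distributed MIS algorithm for sparse graphs using Nash-Williams decomposition. *Distributed Computing*, 2010.
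4. L. Blin, F. V. Fomin, P. Fraigniaud, S. Gay, P. A. Golovach, P. Montealegre, I. Rapaport, I. Todinca. What can be computed locally revisited: first-order logic on sparse graphs in distributed computing. arXiv:2411.14825.
5. F. Brandão, A. Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.
6. Y.-J. Chang, S. Pettie, T. Saranurak, H. Zhang. Near-optimal distributed triangle enumeration via expander decompositions. *J. ACM*, 2021.
7. J. Dreier, S. Toruńczyk. A rank-preserving locality theorem. arXiv:2606.23180, 2026.
8. T. Eden, N. Fiat, O. Fischer, F. Kuhn, R. Oshman. Sublinear-time distributed algorithms for detecting small cliques and even cycles. *Distributed Computing*, 2022.
9. M. Elberfeld, M. Grohe, T. Tantau. Where first-order and monadic second-order logic coincide. *ACM Trans. Comput. Logic*, 2016.
10. G. Even et al. Three notes on distributed property testing. DISC 2017.
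11. O. Fischer, T. Gonen, F. Kuhn, R. Oshman. Possibilities and impossibilities for distributed subgraph detection. SPAA 2018.
12. F. V. Fomin, P. Fraigniaud, P. Montealegre, I. Rapaport, I. Todinca. Distributed model checking on graphs of bounded treedepth. arXiv:2405.03321, 2024.
13. M. Grohe, S. Kreutzer, S. Siebertz. Deciding first-order properties of nowhere dense graphs. *J. ACM*, 2017.
14. M. Grohe, N. Schweikardt. A rank-preserving Gaifman normal form. arXiv:2606.11993, 2026.
15. B. Kalyanasundaram, G. Schnitger. The probabilistic communication complexity of set intersection. *SIAM J. Discrete Math.*, 1992.
16. J. H. Korhonen, J. Rybicki. Deterministic subgraph detection in broadcast CONGEST. OPODIS 2017.
17. J. Nešetřil, P. Ossona de Mendez. *Sparsity: Graphs, Structures, and Algorithms*. Springer, 2012.
18. J. Nešetřil, P. Ossona de Mendez. A distributed low tree-depth decomposition algorithm for bounded expansion classes. *Distributed Computing*, 2016.
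19. P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
20. X. Zhu. Colouring graphs with bounded generalized colouring number. *Discrete Mathematics*, 2009.
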